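\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wM}{\widetilde M}
\newcommand{\wP}{\widetilde P}
\numberwithin{equation}{section}

\begin{document}
\title{Almost nonnegative curvature and positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed manifold with finite fundamental group, bounded diameter and $-\eps\le\sec\le1$ admits a metric of positive Ricci curvature once $\eps$ is small. No lower volume bound is assumed, and the upper curvature bound can be weakened to an averaged $L^p$ bound on the scalar curvature, $p>n/2$. Thus the theorem of B\"ohm and Wilking on nonnegatively curved manifolds is stable, even under collapse. The Ricci flow makes the Ricci curvature positive away from an almost flat factor. We show that this factor is accounted for by commuting Killing fields of a nearby metric, and use them to rebuild the metric. The result extends to weaker curvature conditions, and in the K\"ahler case the manifold is shown to be Fano.
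\end{abstract}

\maketitle

\section{Introduction}

In \cite{BW}, B\"ohm and Wilking proved that a closed manifold with nonnegative sectional curvature and finite fundamental group admits a metric of positive Ricci curvature. A larger class, which plays a central role in collapsing theory \cite{FY,KPT}, is formed by the {\em almost nonnegatively curved} manifolds. These are the closed manifolds which carry, for each $\eps>0$, a metric with $\sec\ge-\eps$ and $\diam\le1$. It is a natural problem whether they too admit positive Ricci curvature when the fundamental group is finite.

The known positive answers use symmetry, or a stronger curvature condition together with a volume bound. Schwachh\"ofer and Tuschmann \cite{ST} constructed metrics of positive Ricci and almost nonnegative sectional curvature on biquotients and on cohomogeneity one manifolds with finite fundamental group. Searle and Wilhelm \cite{SW} lifted both conditions from orbit spaces. Bamler, Cabezas-Rivas and Wilking \cite{BCW} showed that a noncollapsed manifold with almost nonnegative curvature operator admits a nonnegatively curved metric, to which \cite{BW} applies. As far as we know, the problem has been open even for metrics with $-\eps\le\sec\le1$ and bounded diameter.

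Our first result settles this case, under an integral form of the upper bound. All manifolds $M$ below are connected, and $L^p$ norms are taken with respect to the normalized volume:
$$\|u\|_p=\Big(\frac1{\Vol(M)}\int_M|u|^p\Big)^{1/p}.$$

\begin{theorem}\label{thm:main}
Given $n\ge2$, $p>n/2$ and $\Lambda>0$, there is $\eps=\eps(n,p,\Lambda)>0$ with the following property. Let $(M^n,g)$ be a closed Riemannian manifold with $\sec\ge-\eps$ and
\begin{equation}\label{eq:bounds}
\diam(M)\le1,\qquad \|\scal\|_p\le\Lambda .
\end{equation}
Then $M$ admits a metric of positive Ricci curvature if and only if $\pi_1(M)$ is finite.
\end{theorem}

By scaling we obtain the following.

\begin{corollary}
Given $n$ and $D$, there is $\eps>0$ such that every closed $n$-manifold with finite fundamental group, $-\eps\le\sec\le1$ and $\diam\le D$ admits a metric of positive Ricci curvature.
\end{corollary}

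The lower bound on the sectional curvature cannot be replaced by one on the Ricci curvature, as the $K3$ surface shows. Nor does the theorem reduce to \cite{BW} by a finiteness argument. For instance, the simply connected circle bundles over $S^2\times\mathbb{CP}^2$ have infinitely many homotopy types, and with short fibers they all satisfy the hypotheses for one $\Lambda$ and every $\eps$.

Ni and Zheng \cite{NZ} extended the theorem of \cite{BW} to two weaker conditions, which compare a single curvature with the Ricci curvature. Their Riemannian form was suggested by Hamilton. This extension is stable as well.

\begin{theorem}\label{thm:weak}
Theorem \ref{thm:main} remains true if $\sec\ge-\eps$ is replaced by the assumption that, for one fixed choice of sign,
\begin{equation}\label{eq:weak}
\Ric(v,v)\pm R(v,w,v,w)\ge-\eps\quad\text{for all unit vectors } v,w .
\end{equation}
\end{theorem}

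Here $R(v,w,v,w)$ is the sectional curvature when $v,w$ are orthonormal. For $n\ge3$ the minus sign covers the manifolds with almost nonnegative intermediate Ricci curvature $\Ric_{n-2}$.

For K\"ahler manifolds the flow alone is enough.

\begin{theorem}\label{thm:kahler}
Given an even $n\ge4$, $p>n/2$ and $\Lambda>0$, there are $\eps,\tau>0$ with the following property. Let $(M,J,g)$ be a closed K\"ahler manifold of real dimension $n$ with finite fundamental group. Assume \eqref{eq:bounds} and, for one fixed choice of sign,
\begin{equation}\label{eq:kahler}
\Ric(v,v)\pm R(v,Jv,w,Jw)\ge-\eps\quad\text{for all unit vectors } v,w .
\end{equation}
Then the Ricci flow starting from $g$ has positive Ricci curvature at time $\tau$. In particular $M$ is Fano.
\end{theorem}

For $\eps=0$, condition \eqref{eq:kahler} is the nonnegativity in rank one of the cross quadratic bisectional curvature or of its dual. In that case the Fano property was proved in \cite{NZ}.

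The proof has three steps. In \S2 we add an error term to the time-dependent invariant sets of \cite{BW,NZ}. After a definite time the Ricci curvature is uniformly positive on the complement of an almost parallel, almost flat subbundle $E$. The estimates give no sign along $E$, and $E$ is nonzero for the circle bundles above. In \S3 we show, using the structure theory of Cheeger, Fukaya and Gromov \cite{CFG}, that finiteness of $\pi_1(M)$ forces an abelian algebra of Killing fields to project isomorphically onto $E$. The orbits of this algebra need not be closed, nor nearly tangent to $E$. In \S4 we construct a new metric adapted to them.

Our method does not remove the bound on the scalar curvature, and the unrestricted problem remains open.

\begin{conjecture}
The constant $\eps$ in Theorem \ref{thm:main} can be chosen to depend only on $n$.
\end{conjecture}

\section{Ricci dominated curvature and its evolution}

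We treat the Riemannian and K\"ahler cases together. Let $\mathcal B$ be the bundle of symmetric $2$-tensors in the first case, and of $J$-invariant symmetric $2$-tensors in the second. The curvature acts on $\mathcal B$ by $(\Ro B)_{ik}=R_{ipkq}B_{pq}$. For $L\ge1$ and $\eps\ge0$, call $g$ {\em $(L,\eps)$-dominated} if
\begin{equation}\label{eq:dom}
|\Ro B(v,v)|\le L\,|B|\,S(v,v)\quad\text{for all $v$ and all $B\in\mathcal B$},\qquad S:=\Ric+\eps g .
\end{equation}
This implies $S\ge0$.

\begin{lemma}\label{lem:dom}
Each of the conditions $\sec\ge-\eps$, \eqref{eq:weak} and \eqref{eq:kahler} implies that $g$ is $(n(n+3),2n\eps)$-dominated.
\end{lemma}

\begin{proof}
For a unit vector $w$ put $R_w=\Ro(w\otimes w)$ in the Riemannian case and $R_w=\Ro(w\otimes w+Jw\otimes Jw)$ in the K\"ahler case. In the latter, $R_w(v,v)=R(v,Jv,w,Jw)$. Each hypothesis gives
$$A_w:=a\Ric+bR_w+\eps g\ge0,\qquad (a,b)=(0,1)\text{ or }(1,\pm1).$$
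Complete $w$ to an orthonormal, respectively unitary, frame with $N=n$, respectively $N=n/2$, elements. The corresponding forms $R_{w_j}$ add up to $\Ric$. Hence
$$0\le A_w\le\kappa\Ric+N\eps g,\qquad \kappa=Na+b\in[1,n+1].$$
So $S=\Ric+2n\eps g$ satisfies $S\ge n\eps g$, $\pm\Ric\le S$ and $A_w\le\kappa S$. It follows that $\pm R_w\le(n+3)S$. Now diagonalize $B$.
\end{proof}

\begin{lemma}\label{lem:null}
If $g$ is $(L,\eps)$-dominated, then with $C=C(n)$,
\begin{equation}\label{eq:null}
|R(v,\cdot,\cdot,\cdot)|^2\le CL^2(\tr S)\,S(v,v),\qquad |R|\le CL(\scal+n\eps).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, $|\Ro B(v,x)|^2\le L^2|B|^2S(v,v)S(x,x)$. Put $T=R(v,\cdot,\cdot,\cdot)$, so that $\Ro B(v,x)=T(e_p,x,e_q)B_{pq}$. For the first inequality it suffices to see that these contractions determine $T$ among the $3$-tensors with the same symmetries. Suppose that they vanish.

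In the Riemannian case $T(w,x,w)=0$. So $T$ is totally skew, and it vanishes by the Bianchi identity. In the K\"ahler case the Bianchi identity gives
$$0=T(w,x,w)+T(Jw,x,Jw)=T(Jx,w,Jw),$$
so the $J$-invariant $2$-form $T(Jx,\cdot,\cdot)$ vanishes for every $x$.

The second inequality is the trace of the first.
\end{proof}

The next statement is the argument of \cite{BW}, and of \cite[\S3]{NZ} in the K\"ahler case, with an error term included.

\begin{proposition}\label{prop:pres}
There is $c=c(n)>0$ with the following property. Let $g(t)$, $0\le t\le\tau\le1$, be a Ricci flow on a closed manifold, and put $k(t)=1+\max|R_{g(t)}|$. If $g(0)$ is $(L,\eps)$-dominated, $0<\eps\le1$, and $\int_0^\tau k\,dt\le c/L$, then every $g(t)$ is $(2L,3\eps)$-dominated.
\end{proposition}

\begin{proof}
In evolving orthonormal frames \cite{Ha} we have $(\partial_t-\Delta)\Ric=2\Ro\Ric$ and $(\partial_t-\Delta)R=Q$, where
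$$Q_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
For a constant $C_1=C_1(n)$ to be chosen, put $c=1/C_1$ and
$$L(t)=L+C_1L^2\int_0^tk\le2L,\qquad S=\Ric+(2+t)\eps g .$$
We claim that $\Phi=L(t)S(v,v)-\Ro B(v,v)$ stays positive for all $|v|=1$ and $|B|\le1$. This holds at $t=0$.

At a first zero of $\Phi$ the metric is still $(L(t),(2+t)\eps)$-dominated. In $\mathring QB(v,v)$, the middle term of $Q$ contributes $2\Ro(\Ro B)(v,v)$, and the other two are quadratic in $R(v,\cdot,\cdot,\cdot)$. Since $\tr S\le Ck$, \eqref{eq:dom} and \eqref{eq:null} give
$$|\mathring QB(v,v)|+2L(t)\,|\Ro\Ric(v,v)|\le C_2(n)L^2k\,S(v,v).$$
Extend $v$ and $B$ by parallel transport along radial geodesics, and keep them constant in time in the evolving frames. With $C_1=C_2$ we obtain at this zero
$$(\partial_t-\Delta)\Phi\ge\big(L'(t)-C_2L^2k\big)S(v,v)+L(t)\eps>0 .$$
This is impossible at a first zero.
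\end{proof}

We also need the smoothing theorem for integral curvature bounds, due to D. Yang \cite{Ya}, in the volume normalized form used by Dai, Petersen and Wei \cite{DPW}.

\begin{lemma}\label{lem:smooth}
Let $(M^n,g)$ be closed with $\Ric\ge-g$, $\diam\le1$ and $\|R\|_p\le K$, where $p>n/2$. There are $\tau_0,C>0$ and $\gamma<1$, depending only on $n,p,K$, such that the Ricci flow from $g$ exists on $[0,\tau_0]$ and satisfies $|R|\le Ct^{-\gamma}$.
\end{lemma}

We recall why no volume bound enters. Fix $\nu\in(n,2p)$. By \cite{Ga} there is a uniform Sobolev inequality
$$\|u\|_{2\nu/(\nu-2)}^2\le C(\|\nabla u\|_2^2+\|u\|_2^2)$$
in the normalized norms. It persists, with a larger constant, as long as $\int_0^t\max|R|\le1$. If also $\|R\|_p\le2K$, then H\"older's inequality and interpolation give
$$\big\||R|u^2\big\|_1\le\delta\|\nabla u\|_2^2+C_\delta\|u\|_2^2 .$$
Applied to $(\partial_t-\Delta)|R|\le C|R|^2$, this yields $\|R\|_p\le e^{Ct}K$ and, by Moser iteration, $|R|\le Ct^{-\nu/2p}$. The last bound is integrable, so both provisional assumptions hold for a definite time.

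Now fix $n,p,\Lambda,L$, and consider a sequence of closed $(L,\eps_i)$-dominated manifolds $M_i$ satisfying \eqref{eq:bounds}, with $0<\eps_i\to0$. By Lemmas \ref{lem:null} and \ref{lem:smooth} and Proposition \ref{prop:pres}, there is $\tau=\tau(n,p,\Lambda,L)>0$ such that their Ricci flows are $(2L,3\eps_i)$-dominated on $[0,\tau]$. {\em From now on $g_i$ denotes the metric at time $\tau$.} The integrable curvature bound and Shi's estimates give
\begin{equation}\label{eq:reg}
\diam(M_i,g_i)\le D,\qquad |\nabla^lR_{g_i}|\le A_l\quad(l\ge0).
\end{equation}

Given points $x_i\in M_i$, pull the flows back by the $g_i$-exponential maps at $x_i$ to a Euclidean ball of a small fixed radius $r$. A subsequence converges smoothly to a Ricci flow on this ball for $t\in[\tau/2,\tau]$. We call its final metric a {\em local limit}. Tensor fields with uniformly bounded derivatives of all orders subconverge in the same charts.

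\begin{theorem}\label{thm:gap}
After passing to a subsequence, there are $m\in\{0,\dots,n\}$ and $c>0$ such that the following hold.
\begin{enumerate}
\item The lowest $m$ eigenvalues of $\Ric(g_i)$ tend to zero uniformly, and the others are at least $c$.
\item Every local limit is locally a product $\mathbb R^m\times N$ with $\Ric_N\ge c$.
\end{enumerate}
\end{theorem}

\begin{proof}
A limit flow is $(2L,0)$-dominated. So for large $C$ the tensor $Z=e^{Ct}\Ric$ satisfies $Z\ge0$ and $(\partial_t-\Delta)Z\ge0$. We use Hamilton's strong maximum principle \cite[\S8]{Ha}.

The sum of the lowest $j$ eigenvalues of $Z$ is a nonnegative viscosity supersolution of the heat equation. If it vanishes at one point at time $\tau$, it vanishes identically. Thus $\ker Z$ has constant rank at time $\tau$, and by semicontinuity it has the same rank in a backward space-time neighborhood of each point. For a local section $v$ of this kernel,
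$$0=(\partial_t-\Delta)\big(Z(v,v)\big)=\big((\partial_t-\Delta)Z\big)(v,v)+2\sum_jZ(\nabla_jv,\nabla_jv).$$
So the kernel is parallel. By \eqref{eq:null} it lies in the nullity of $R$, and hence is tangent to a flat local factor.

Choose base points $o_i$ and a subsequence along which the eigenvalues of $\Ric(g_i)$ at $o_i$ converge. Let $m$ be the number of zero limits. Any point of $M_i$ is joined to $o_i$ by a bounded number of steps of length at most $r/2$. Taking local limits along such chains shows that the kernel has rank $m$ in every local limit. Since the centers are arbitrary, the uniform statements follow.
\end{proof}

\section{Killing fields along the flat factor}

We use the following form of the structure theorem for collapse with bounded curvature and diameter. It combines Fukaya's description of limits of frame bundles \cite{Fu} with the equivariant fibration, the affine structure and the invariant metric of \cite[\S\S2--4]{CFG}. See also \cite[Theorem 0.2]{Ro}.

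\begin{theorem}[Fukaya; Cheeger--Fukaya--Gromov]\label{thm:CFG}
Let $(M_i^n,g_i)$ be closed manifolds satisfying \eqref{eq:reg}, and let $\pi:P_i\to M_i$ be their orthonormal frame bundles. After passing to a subsequence, there are a closed Riemannian manifold $Y$, fiber bundles $f_i:P_i\to Y$, and $O(n)$-invariant metrics $G_i$ on $P_i$, with quotient metrics $g_i'$ on $M_i$, such that the following hold.
\begin{enumerate}
\item The fibers of $f_i$ are connected nilmanifolds with uniformly bounded second fundamental forms, and $df_i$ is uniformly bi-Lipschitz on their normal spaces.
\item There is a locally constant sheaf of nilpotent Lie algebras on $M_i$ whose sections over $U$ are $O(n)$-invariant Killing fields of $G_i$ on $\pi^{-1}(U)$. Evaluation at any frame maps the stalk isomorphically onto the tangent space of the fiber of $f_i$.
\item The difference between $G_i$ and the canonical metric of $P_i$, and the difference $g_i'-g_i$, tend to zero in every $C^l$ norm.
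\end{enumerate}
\end{theorem}

If the sequence does not collapse, the fibers are points and this is the Cheeger--Gromov compactness theorem.

Apply the theorem to the sequence of \S2, and {\em assume that $n\ge3$ and that each $\Gamma_i=\pi_1(M_i)$ is finite}. The components of $P_i$ then have finite fundamental groups. So do the components of $Y$, because the fibers of $f_i$ are connected.

We drop the index $i$. Constants are independent of $i$, and $o(1)$ refers to $i\to\infty$. On $M$ and on its compact universal cover $\wM$ we use the metric $g'$, for which Theorem \ref{thm:gap} still holds by (3). Let $E$ be the sum of the eigenspaces of the lowest $m$ eigenvalues of $\Ric(g')$, and let $\Pi$ be the orthogonal projection onto $E$. In local limits $E$ becomes the flat factor, so
\begin{equation}\label{eq:E}
|\nabla^l\Pi|=o(1)\quad(l\ge1),\qquad |R(\Pi\,\cdot,\cdot,\cdot,\cdot)|=o(1).
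\end{equation}

On $\wM$ the sheaf in (2) is constant. Its sections form a Lie algebra $\ft$ of Killing fields on the pulled back bundle $\wP$, and $\ft$ is normalized by $\Gamma$. A nilpotent subalgebra of a compact Lie algebra is abelian, so $\ft$ is abelian. Each $\xi\in\ft$ projects to a Killing field $\xi^M$ on $\wM$. We give $\ft$ the $\Gamma$-invariant Euclidean norm $\|\xi\|=\|\xi\|_2$, computed on $\wP$.

\begin{lemma}\label{lem:kill}
There is $C$ such that any two $\ft$-orbits in $\wM$ are at distance at most $C$. For all $\xi\in\ft$ we have, pointwise,
\begin{gather}
C^{-1}\|\xi\|\le|\xi|\le C\|\xi\|,\qquad |\nabla^l\xi|+|\nabla^l\xi^M|\le C_l\|\xi\|,\label{eq:harnack}\\
|\nabla(\Pi\xi^M)|=o(1)\|\xi\|.\label{eq:par}
\end{gather}
\end{lemma}

\begin{proof}
The $\ft$-orbits in $\wP$ are the components of the fibers of $\wP\to Y$. The orbit space is therefore a covering of $Y$. As $Y$ is fixed and its components have finite fundamental groups, the components of this covering have bounded diameter. So two orbits in one component of $\wP$ are joined by a path of bounded length which is normal to the orbits. Projecting to $\wM$ gives the first claim.

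The function $|\xi|$ is invariant under $\ft$ and $O(n)$. For $X$ normal to an orbit,
$$X|\xi|^2=-2\langle\nabla_\xi\xi,X\rangle=-2\langle\mathrm{II}(\xi,\xi),X\rangle .$$
Integration along the above paths gives the two-sided bound on $|\xi|$.

For a tensor field $\sigma$ on a closed manifold, Landau's inequality along complete geodesics gives
\begin{equation}\label{eq:landau}
\sup|\nabla\sigma|^2\le C\sup|\sigma|\cdot\sup|\nabla^2\sigma|,
\end{equation}
with a dimensional constant. The second covariant derivative of a Killing field is its contraction with the curvature tensor. Together with \eqref{eq:landau} this gives the derivative bounds in \eqref{eq:harnack}. Together with \eqref{eq:E} it gives $|\nabla^2(\Pi\xi^M)|=o(1)\|\xi\|$, and \eqref{eq:landau} then yields \eqref{eq:par}.
\end{proof}

The main point is that these fields account for all of $E$.

\begin{theorem}\label{thm:onto}
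After passing to a subsequence, there are $c>0$ and $\Gamma$-invariant subspaces $\fa\subset\ft$ of dimension $m$ such that $|\Pi\xi^M|\ge c\|\xi\|$ everywhere, for all $\xi\in\fa$.
\end{theorem}

\begin{proof}
Let $q(\xi)$ be the mean of $|\Pi\xi^M|^2$ over $\wM$. The function $|\Pi\xi^M|^2$ is $\ft$-invariant, so Lemma \ref{lem:kill} gives
\begin{equation}\label{eq:q}
|\Pi\xi^M|^2=q(\xi)+o(1)\|\xi\|^2
\end{equation}
at every point. We may assume that the eigenvalues of the $\Gamma$-invariant quadratic form $q$ converge. Let $\fa$ be the sum of the eigenspaces whose eigenvalues have positive limits. It is $\Gamma$-invariant and satisfies the required inequality. It remains to show that $\dim\fa=m$.

The fields $\Pi\xi^M$ with $\xi\in\fa$ span a subbundle of $E$ of rank $\dim\fa$. Suppose that its orthogonal complement $E'$ in $E$ has rank $m'>0$. We shall produce a Euclidean factor in the universal cover of $Y$.

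Call a distribution {\em almost parallel} if its orthogonal projection has bounded derivatives of all orders and its first derivative is $o(1)$. By \eqref{eq:E}--\eqref{eq:par}, $E'$ is almost parallel. It is invariant under $\ft$ and $\Gamma$, so it descends to $M$. Splitting $\xi$ along $\fa\oplus\fa^\perp$ and using \eqref{eq:q}, we get
\begin{equation}\label{eq:perp}
\langle e,\xi^M\rangle=o(1)\|\xi\|\qquad(e\in E',\ |e|=1,\ \xi\in\ft).
\end{equation}

Let $\mathcal D$ be the horizontal lift of $E'$ for the Riemannian submersion $\pi:(P,G)\to(M,g')$. In a local limit, $E'$ is tangent to a flat factor $\mathbb R^{m'}$, and $G$ becomes the canonical metric of the frame bundle. That metric locally splits off the same factor, with tangent distribution the limit of $\mathcal D$. Hence $\mathcal D$ is almost parallel, and its planes have sectional curvature $o(1)$. By \eqref{eq:perp} and \eqref{eq:harnack}, the angle between $\mathcal D$ and the fibers of $f$ tends to $\pi/2$.

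Let $\mathcal H$ be the normal distribution of the fibers of $f$. By \eqref{eq:harnack} it has bounded derivatives of all orders. Let $\mathcal D'$ be the orthogonal projection of $\mathcal D$ to $\mathcal H$. The projections onto $\mathcal D$ and $\mathcal D'$ differ by $o(1)$ in $C^0$, and hence in $C^1$ by \eqref{eq:landau}. Thus $\mathcal D'\subset\mathcal H$ is an almost parallel distribution of rank $m'$, invariant under the local Killing fields, whose planes have curvature $o(1)$.

The metric $G$ induces a metric $h_i$ on $Y$ for which $f$ is a Riemannian submersion. By Theorem \ref{thm:CFG}(1), $h_i$ is uniformly bi-Lipschitz to a fixed metric. By O'Neill's formulas and the bounds on $\mathcal H$, its curvature is bounded together with all derivatives.

The distribution $\mathcal D'$ descends to an almost parallel distribution on $(Y,h_i)$. For unit sections $X,X'$ of $\mathcal D'$, the vertical part of $\nabla_XX'$ is $o(1)$, since $\mathcal D'$ is horizontal and almost parallel. By O'Neill's formula, the planes of the descended distribution therefore also have curvature $o(1)$.

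Cheeger--Gromov compactness now gives a smooth metric on $Y$ with a parallel distribution of rank $m'$ whose leaves are flat. By de Rham's theorem the universal cover of a component of $Y$ splits off $\mathbb R^{m'}$. But this cover is compact, a contradiction.
\end{proof}

\section{Metrics of positive Ricci curvature}

In this section we consider the following data on a closed simply connected manifold $\wM$ with an action of a finite group $\Gamma$:
\begin{itemize}
\item an abelian Lie algebra $\fa$ of vector fields, normalized by $\Gamma$, whose nonzero elements vanish nowhere;
\item an $\fa$-invariant, $\Gamma$-equivariant $1$-form $\theta$ with values in $\fa$, such that $\theta(\xi)=\xi$ for $\xi\in\fa$;
\item a positive semidefinite symmetric tensor $\bar g$, invariant under $\fa$ and $\Gamma$, whose kernel is spanned by $\fa$.
\end{itemize}
Then $\bar g$ is a metric on the local orbit spaces of $\fa$. We denote its Ricci tensor by $\overline{\Ric}$.

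For principal torus bundles the next statement is a case of a theorem of Gilkey, Park and Tuschmann \cite{GPT}. We need it when the orbits are not closed.

\begin{proposition}\label{prop:lift}
If $\overline{\Ric}>0$, then $\wM$ admits a $\Gamma$-invariant metric of positive Ricci curvature.
\end{proposition}

\begin{proof}
Choose a $\Gamma$-invariant inner product on $\fa$ and an orthonormal basis $\xi_a$, and write $\theta=\sum\theta^a\xi_a$. The $2$-forms $F^a=d\theta^a$ are basic, that is, locally pulled back from the orbit space. For the metric $g_0=\bar g+\sum\theta^a\otimes\theta^a$ the orbits form a Riemannian foliation with totally geodesic leaves.

For such a foliation the basic forms have a Hodge decomposition, and the basic codifferential $\delta_b$ is the codifferential of $\bar g$ on the local orbit spaces \cite{EH,KT}. So there are unique coexact basic $1$-forms $\alpha^a$ with $\delta_b(F^a+d\alpha^a)=0$. By uniqueness $\sum\alpha^a\xi_a$ is $\Gamma$-equivariant. Adding it to $\theta$, we may assume that
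\begin{equation}\label{eq:harm}
\delta_bF^a=0 .
\end{equation}

Let Greek indices refer to a $\bar g$-orthonormal frame of $\ker\theta$. Put $W_{ab}=F^a_{\mu\nu}F^b_{\mu\nu}$, and let $\overline W$ be its mean over $(\wM,g_0)$. The matrix $\overline W$ is positive definite. Indeed, if $\sum\lambda_aF^a=0$, then $\sum\lambda_a\theta^a$ is closed, hence exact, and so vanishes at some point. Evaluating it there on $\xi_a$ gives $\lambda_a=0$.

Let $u_{ab}$ be the solution with mean zero of
$$\Delta u_{ab}=\tfrac12(W_{ab}-\overline W_{ab})$$
on $(\wM,g_0)$. By uniqueness $u$ is basic and $\Gamma$-equivariant. On basic functions $\Delta$ is the Laplacian of $\bar g$. For small $s>0$ consider the $\Gamma$-invariant metric
$$g_s=\bar g+h_{ab}\,\theta^a\otimes\theta^b,\qquad h_{ab}=s^2\delta_{ab}+s^4u_{ab}.$$
Its Ricci tensor is given by the local Kaluza--Klein formulas (see for example \cite[\S4]{Lo}):
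\begin{align*}
\Ric_{ab}&=-\tfrac12\Delta h_{ab}-\tfrac14h^{cd}h_{cd,\mu}h_{ab,\mu}+\tfrac12h^{cd}h_{ac,\mu}h_{db,\mu}+\tfrac14h_{ac}h_{bd}W_{cd},\\
\Ric_{a\mu}&=\tfrac12h_{ac}F^c_{\mu\nu;\nu}+\tfrac12h_{ac,\nu}F^c_{\mu\nu}+\tfrac14h_{ab}h^{cd}h_{cd,\nu}F^b_{\mu\nu},\\
\Ric_{\mu\nu}&=\overline{\Ric}_{\mu\nu}-\tfrac12h^{ab}h_{ab;\mu\nu}+\tfrac14h^{ab}h_{bc,\mu}h^{cd}h_{da,\nu}-\tfrac12h_{ab}F^a_{\mu\rho}F^b_{\nu\rho}.
\end{align*}
By \eqref{eq:harm} and the choice of $u$,
$$\Ric_{ab}=\tfrac14s^4\,\overline W_{ab}+O(s^6),\qquad\Ric_{a\mu}=O(s^4),\qquad\Ric_{\mu\nu}=\overline{\Ric}_{\mu\nu}+O(s^2).$$
Replace $\xi_a$ by $s^{-2}\xi_a$ in the frame. As $s\to0$, the matrix of $\Ric(g_s)$ then converges uniformly to the positive definite matrix $\frac14\overline W\oplus\overline{\Ric}$.
\end{proof}

\noindent{\em Remark.} No lower bound for $\overline W$ is needed, since $s$ is chosen after the manifold is fixed. This matters below, where $d\theta$ tends to zero along the sequence at an uncontrolled rate.

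\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:weak}]
Finiteness of $\pi_1(M)$ is necessary by Myers' theorem, and the case $n=2$ is clear. Suppose that the converse fails for some $n\ge3$, $p$ and $\Lambda$. By Lemma \ref{lem:dom} we obtain a sequence $M_i$ as in \S\S2--3, none of which admits positive Ricci curvature. By Theorem \ref{thm:gap}, $m>0$.

Take $\fa$ from Theorem \ref{thm:onto} and regard it as an algebra of vector fields on $\wM$. At each point,
$$T_x\wM=\fa(x)\oplus E_x^\perp ,$$
and the angle between the summands is bounded below. Let $\theta$ be the projection onto $\fa$ along $E^\perp$, and put
$$\bar g(X,X')=g'\big(X-\theta(X),\,X'-\theta(X')\big).$$
These data have the invariance required above, and their derivatives of all orders are uniformly bounded. Note that $\bar g$ is in general different from the quotient metric of $g'$, because $\fa$ need not be orthogonal to $E^\perp$.

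In a local limit $\mathbb R^m\times N$, the distribution $E^\perp$ becomes $TN$. The slices $\{y\}\times N$ are transversal to the limit orbits, and the limit of $\bar g$ restricts on them to the metric of $N$. So the local orbit spaces of the limit are isometric to open subsets of $N$, and $\Ric_N\ge c$. Since the convergence is smooth and the centers are arbitrary, $\overline{\Ric}\ge\frac c2\,\bar g$ on $\wM_i$ for large $i$.

Proposition \ref{prop:lift} now gives a metric of positive Ricci curvature on $M_i=\wM_i/\Gamma_i$, a contradiction.
\end{proof}

\section{K\"ahler cases}

In the K\"ahler setting a symplectic argument rules out the flat factor.

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $\tau$ be the time from \S2 for $L=n(n+3)$. If no $\eps$ works, we obtain a sequence of K\"ahler metrics $g_i$ as in \S\S2--3 whose Ricci curvature is not positive. Hence $m>0$. By Theorem \ref{thm:onto}, $\ft$ contains an element $\xi$ for which $\xi^M$ has no zeros.

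Let $T$ be the closure in the isometry group of $(\wM,g')$ of the group generated by $\ft$. It is a torus. Let $\omega$ be the K\"ahler form of $g_i$ on $\wM$, and let $\bar\omega$ be its average over $T$. Then $\bar\omega$ is closed and cohomologous to $\omega$.

By Theorem \ref{thm:CFG}(3), we have $|\omega|\le C$ and $|\nabla\omega|=o(1)$ with respect to $g'$. The same bounds hold for $\bar\omega$. So the $T$-invariant function $\bar\omega^{n/2}/dV_{g'}$ has gradient $o(1)$, and by Lemma \ref{lem:kill} its oscillation is $o(1)$. Its mean equals that of $\omega^{n/2}/dV_{g'}$, which is $(n/2)!+o(1)$. Therefore $\bar\omega$ is nondegenerate for large $i$.

The $1$-form $\bar\omega(\xi^M,\cdot)$ is closed, and hence exact on $\wM$. It vanishes at a maximum point of its primitive. So $\xi^M$ vanishes there, a contradiction.
\end{proof}

\end{document}
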